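\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Util}{\mathrm{Util}}
\newcommand{\E}{\mathbb{E}}

\title{Obviously Strategy-Proof Mechanisms for Submodular Bidders:\\ Breaking the Doubly Logarithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study welfare maximization in combinatorial auctions with $m$ items and $n$ submodular bidders. Ron [SODA'24] showed that deterministic obviously strategy-proof mechanisms cannot beat the trivial ratio $\min\{m,n\}$. With randomization, the best known ratio is $O(\log\log m)$, due to Rubinstein and Singla [2026]. After two decades of work, this is also the best ratio known for any universally truthful mechanism with polynomial communication.

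We improve this bound exponentially. We give a randomized posted-price mechanism with approximation ratio $O(\log\log\log\min\{m,n\})$. It is obviously strategy-proof for every outcome of its coins, and it runs in polynomial time with value and demand queries. The main idea is to sell a random part of the items at random discounts. These items supply the bidders with cheap substitutes, which makes their demand for the other items predictable from a sample.

For gross substitutes bidders, the same idea gives the ratio $O(\log^*\min\{m,n\})$.
\end{abstract}

\section{Introduction}
Suppose that a seller has one item and knows nothing about the bidders. She can set aside a random half of them, ask for their values, and offer the item to the others, one at a time, at the highest value she heard. With probability at least $1/4$ the item reaches a bidder who values it most. No bidder has to think about her rivals: either her answer has no effect on her own outcome, or she faces a price that she can take or leave.

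Li \cite{Li17} formalized this kind of simplicity. A mechanism is \emph{obviously strategy-proof} if, whenever a bidder speaks, the worst outcome that can follow her prescribed message is as good for her as the best outcome that can follow another message. Every such mechanism is a dominant-strategy mechanism, and in particular it is truthful. How much welfare can these mechanisms guarantee when there are many items?

In a combinatorial auction, $m$ items are divided among $n$ bidders who have private valuations over bundles, and the objective is the sum of the values. For deterministic mechanisms the answer is discouraging. Bade and Gonczarowski \cite{BG17} ruled out exact optimization for additive bidders. Ron \cite{Ron24} proved that, under individual rationality and no-negative-transfers, no ratio better than $\min\{m,n\}$ is possible for additive or unit-demand bidders, and hence for gross substitutes or submodular bidders. Ron and Schoepflin \cite{RoS25} then showed that randomization gives constant ratios for additive and for unit-demand bidders, and asked what happens for richer classes such as submodular valuations.

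Here the study of obvious strategy-proofness meets one of the oldest problems in algorithmic mechanism design. Lehmann, Lehmann and Nisan \cite{LLN06} gave a greedy $2$-approximation for submodular bidders, and asked whether an efficient truthful mechanism can also achieve a constant. The ratio has since been reduced from $O(\sqrt m)$ \cite{DNS05} to $O(\log^2 m)$ \cite{DNS06}, $O(\log m\log\log m)$ \cite{Dob07}, $O(\log m)$ \cite{KV12}, $O(\sqrt{\log m})$ \cite{Dob16}, $O((\log\log m)^3)$ \cite{AS19}, $O((\log\log m)^2)$ \cite{AKS21}, and recently $O(\log\log m)$ \cite{RuS26}. The leading mechanisms post prices, and such mechanisms are obviously strategy-proof (see \cite{RoS25}). Thus $O(\log\log m)$ is the state of the art for both questions.

\subsection*{Our Results I: Submodular Bidders}
A randomized mechanism is \emph{universally obviously strategy-proof} if it is a distribution over deterministic obviously strategy-proof mechanisms. Throughout, logarithms are in base $2$ and
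\[
\mu=\max\{16,\min\{m,n\}\}.
\]
Our mechanisms satisfy individual rationality and no-negative-transfers for every outcome of their coins.

\begin{theorem}\label{thm-sub}
Combinatorial auctions with submodular bidders have a universally obviously strategy-proof mechanism that gives an $O(\log\log\log\mu)$ approximation to the social welfare. The mechanism runs in polynomial time using value and demand queries.
\end{theorem}

In particular, there is an efficient universally truthful $O(\log\log\log m)$ approximation. Value queries alone would not suffice: with polynomially many of them, universally truthful mechanisms cannot achieve the ratio $m^{1/2-\varepsilon}$ \cite{Dob11}. Theorem \ref{thm-sub} also gives the ratio $O(\log\log\log n)$, however many items there are. We have not optimized the constants.

We outline the proof. The mechanisms of \cite{AS19,AKS21,RuS26} search for a price for each item by simulating sales to groups of bidders. In \cite{RuS26} the loss is logarithmic in the number of candidate prices, and there are $\Theta(\log m)$ candidates. Consecutive candidates differ by a constant factor, and for a good reason. If the gap is larger, an item may have no good price: it is too expensive for the right bidder at one candidate, and at the next it goes to a wrong bidder for negligible revenue.

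We show that $O(\log\log\mu)$ candidates are enough. A random third of the items forms a \emph{buffer}, which is sold at random discounts. A bidder who can buy cheap substitutes in the buffer will pay little for other items. We make this quantitative in Lemmas \ref{lem-mass} and \ref{lem-sub}. For each parameter $\sigma$, a set of bidders has an \emph{envelope}, which assigns a number to every item. These numbers add up to $O(\sigma^2\log\mu)\cdot\OPT$ in expectation. Yet, however the items outside the buffer are priced, the bidders spend only $O(\OPT/\sigma)$ at prices that are at least twice the envelope. The envelope does not depend on those prices, so one sample estimates it for the entire search.

Consequently, sales at high multiples of an estimated base price are polynomially rare, and we can afford polynomial gaps. After an initial doubling phase, the multiple $\lambda$ is followed by roughly $\lambda^{6/5}$. This argument uses decreasing marginal values, whereas all the earlier bounds listed above hold for the larger class of fractionally subadditive valuations.

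Several ingredients come from earlier work. Learning item prices on groups of bidders is due to \cite{AS19,AKS21}. Our search rule is a weighted majority rule \cite{LW94}, and it plays the role of the learner of \cite{RuS26}. We split welfare into revenue and utility as in \cite{FGL15}. The envelope is a subsampled run of the greedy algorithm of \cite{LLN06}. Related uses of greedy on a sample appear in \cite{KP09,KMVV13,DKL24}, and the symmetry between sampled and real bidders is standard \cite{AKW14}. Qiu \cite{Qiu26} allocates some items at random and then auctions the rest by marginal values, in a mechanism for two submodular bidders. Our first step is of the same kind. The new ingredients are the buffer, the bound on sales above the envelope, and the sparse set of candidate prices.

\subsection*{Our Results II: Gross Substitutes Bidders}
For gross substitutes bidders, putting more items on sale never increases the demand for a given item. We can therefore use one buffer to price a better buffer, and repeat. Recall that $\log^*\mu$ is the number of times the logarithm must be applied to $\mu$ to reach a value of at most $1$.

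\begin{theorem}\label{thm-gs}
Combinatorial auctions with gross substitutes bidders have a universally obviously strategy-proof mechanism that gives an $O(\log^*\mu)$ approximation to the social welfare. The mechanism runs in polynomial time using value and demand queries.
\end{theorem}

For this class the VCG mechanism is efficient, but it is not obviously strategy-proof. To our knowledge, the best previous obviously strategy-proof ratio was again $O(\log\log m)$. The optimal deterministic ratio is $\min\{m,n\}$ \cite{Ron24}.

\subsection*{Open Questions}
We do not obtain a constant ratio, and we prove no lower bounds. It remains to decide whether either theorem can be improved to a constant. It would also be interesting to beat $O(\log\log m)$ for fractionally subadditive bidders by any efficient truthful mechanism.

\subsection*{Structure of the Paper}
Section \ref{sec-prelim} contains the definitions and the parts that the two mechanisms share. We prove Theorem \ref{thm-sub} in Section \ref{sec-sub} and Theorem \ref{thm-gs} in Section \ref{sec-gs}. Routine proofs are in Appendix \ref{app}.

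\section{Preliminaries and Basic Observations}\label{sec-prelim}
The items are $M=\{1,\ldots,m\}$ and the bidders are $N=\{1,\ldots,n\}$. Each valuation $v_i:2^M\to\mathbb R_{\ge0}$ is monotone and has $v_i(\emptyset)=0$. We write $v(X\mid Y)=v(X\cup Y)-v(Y)$ and omit the braces around single items. For a vector $p$, let $p(X)=\sum_{j\in X}p_j$. A maximum over an empty set is $0$.

A valuation is \emph{submodular} if $v(j\mid Y)\ge v(j\mid Y')$ whenever $Y\subseteq Y'$. A bundle is \emph{demanded} at prices $p$ if it maximizes $v(X)-p(X)$. A valuation is \emph{gross substitutes} \cite{KC82} if, whenever $X$ is demanded at $p$ and $p'\ge p$, some bundle demanded at $p'$ contains all items of $X$ whose price has not changed. Such valuations are submodular \cite{LLN06}. A \emph{value query} asks for the value of a bundle, and a \emph{demand query} asks for a demanded bundle.

Let $\OPT$ be the optimal welfare. A mechanism gives an $\alpha$ approximation if its expected welfare is at least $\OPT/\alpha$ on every valuation profile. For the analysis, fix an optimal allocation $(O_1,\ldots,O_n)$ that allocates all items. If $j\in O_i$, we call $i$ the \emph{owner} of $j$ and set $a_j=v_i(j\mid O_i\cap\{1,\ldots,j-1\})$. By submodularity,
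\begin{equation}\label{eq-support}
a(M)=\OPT\qquad\text{and}\qquad v_i(X)\ge a(X)\quad\text{for all }X\subseteq O_i.
\end{equation}

\subsubsection*{Gifts, Buffer Items and Main Items}
Both mechanisms begin by labeling each item independently as a \emph{gift}, a \emph{buffer} item or a \emph{main} item, with probability $1/3$ each. Every gift goes for free to an independent, uniformly random bidder. Let $F_i$ be the gifts of bidder $i$. For a bundle $X$ of non-gift items, let
\[
w_i(X)=v_i(X\mid F_i).
\]
The function $w_i$ is monotone and submodular, and $w_i\le v_i$. The gifts are what allows the bounds to depend on $\mu$ instead of $m$:

\begin{lemma}\label{lem-gift}
$\E\big[\sum_{j\text{ non-gift}}\max_{i\in N}w_i(j)\big]\le3\mu\cdot\OPT$.
\end{lemma}

\subsubsection*{Posted-Price Auctions}
Let $G$ be a set of bidders, and let $R$ be a set of non-gift items with prices $p_j\ge0$. In the \emph{auction of $R$ to $G$}, the bidders of $G$ arrive in the order of their indices. Bidder $i$ buys a bundle $X$ of remaining items that maximizes $w_i(X)-p(X)$, and her utility is $v_i(X\cup F_i)-p(X)$. She breaks ties by minimizing $\sum_{j\in X}2^j$. We call an item $j$ a \emph{bargain} if its owner belongs to $G$, it is available when she arrives, and $p_j\le a_j/2$.

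\begin{lemma}\label{lem-auction}
Every such auction has the following properties.
\begin{enumerate}
\item The revenue is at most $\OPT$.
\item Bidder $i$ never buys an item $j$ with $p_j\ge w_i(j)$.
\item The total utility of $G$ is at least $\frac12\sum_{j\text{ a bargain}}a_j$.
\end{enumerate}
\end{lemma}
The welfare of $G$ is the revenue plus the total utility. To \emph{simulate} an auction is to compute its course by demand queries, without allocating items or charging payments.

\subsubsection*{Obviously Strategy-Proof Mechanisms}
We use the model of \cite{Ron24}. A deterministic mechanism is a protocol tree in which one bidder speaks at each node, and each leaf specifies an allocation and payments. A strategy maps a valuation to a message at every node of the bidder. It is \emph{obviously dominant} if the following holds for every valuation and every node of the bidder that she can reach while following it: her lowest possible utility if she keeps following it is at least her highest possible utility if she sends another message at this node. Both extremes range over all behaviors of the other bidders. The mechanism is \emph{obviously strategy-proof} if the prescribed strategies are obviously dominant. \emph{Individual rationality} means that these strategies give nonnegative utilities, and \emph{no-negative-transfers} means that payments are nonnegative.

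\begin{lemma}\label{lem-osp}
Fix the gifts and a set $G$ of bidders. Consider a mechanism that queries only bidders outside $G$, uses the answers to set nonnegative item prices, and runs one auction to $G$. Bidders outside $G$ receive only their gifts and pay nothing. This mechanism is obviously strategy-proof and satisfies individual rationality and no-negative-transfers.
\end{lemma}
The three lemmas above are proved in Appendix \ref{app-basic}.

\section{A Mechanism for Submodular Valuations}\label{sec-sub}
We describe the mechanism in Subsection \ref{subsec-mech}. In Subsection \ref{subsec-proof} we state three lemmas and deduce Theorem \ref{thm-sub} from them. The remaining subsections prove the lemmas.

\subsection{The Mechanism}\label{subsec-mech}
\subsubsection*{The Ladder}
Let $L=\lceil\log\mu\rceil+11$ and $d=\lceil\log L\rceil+16$. Define integers $x_0<x_1<\cdots<x_K$ by $x_0=0$ and
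\[
x_{k+1}=\begin{cases}x_k+1&\text{if }x_k<5d,\\ x_k+\lfloor x_k/5\rfloor&\text{otherwise,}\end{cases}
\]
where $K$ is the first index with $x_K\ge L$. The indices $0,\ldots,K$ are called \emph{rungs}. A rung $k<K$ is \emph{low} if $x_k<5d$, and \emph{high} otherwise. For a high rung, let $d_k=\lfloor x_k/5\rfloor$ and $\sigma_k=4^{d_k}$. The numbers $d_k$ are distinct integers that are at least $d$, so
\begin{equation}\label{eq-geom}
\sum_{k\text{ high}}2^{-d_k}\le2^{1-d}.
\end{equation}
There are at most $5d$ low rungs, and $x_{k+1}\ge1.1x_k$ at every high rung. Hence $K=O(\log L)$. The number of rounds of the search is
\[
T=7\lceil\log(K+1)\rceil=O(\log\log\log\mu).
\]
Since $K\le L$, we also have $T\le7L$.

\subsubsection*{Groups and Buffer Prices}
Each bidder independently joins one of four sets $H,S,A,Z$, with probability $1/4$ each. Each bidder of $A$ then joins one of $A_1,\ldots,A_T$ uniformly at random. The set $H$ prices the buffer, $S$ determines base prices for the main items, and $A_t$ takes part in round $t$. The set $Z$ is never queried.

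For a non-gift item $j$, let $h_j=\max_{i\in H}w_i(j)$. We say that $j$ is \emph{capped for} a set $G$ of bidders if $w_i(j)\le h_j$ for all $i\in G$. Each buffer item draws an independent uniform level $\ell_j\in\{0,\ldots,L-1\}$. Its price in all rounds is
\[
\beta_j=2^{-\ell_j}h_j.
\]

\subsubsection*{Envelopes}
Let $G\in\{S,A\}$ and $\sigma\ge1$. The following procedure defines the \emph{$\sigma$-envelope} $e$ of $G$. It does not allocate anything. Toss a fresh coin for every item, with probability $\sigma^{-2}$ of heads. Start with $Y_i=\emptyset$ for every $i\in G$, and process the non-gift items $j$ in increasing order:
\begin{enumerate}
\item If $j$ is capped for $G$, let $e_j=\max_{i\in G}w_i(j\mid Y_i)$. Otherwise, let $e_j=0$.
\item If $j$ is a buffer item, its coin is heads, and $\sigma\beta_j/2<e_j\le\sigma\beta_j$, then \emph{select} $j$: add it to the set $Y_i$ of the first bidder who attains the maximum.
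\end{enumerate}
We think of $Y_i$ as substitutes that bidder $i$ could buy for about a $1/\sigma$ fraction of their value. The final sets $Y_i$ are disjoint, and submodularity gives
\begin{equation}\label{eq-Y}
w_i(Y_i)=e(Y_i),\qquad w_i(Y')\ge e(Y')\ \text{ for }Y'\subseteq Y_i,\qquad\sum_{i\in G}e(Y_i)\le\OPT.
\end{equation}
It also gives $w_i(j\mid Y_i)\le e_j$ for every $i\in G$ and every item $j$ that is capped for $G$.

For each high rung $k$, let $e^k(G)$ be the $\sigma_k$-envelope of $G$. Define
\begin{equation}\label{eq-q}
q_j(G)=2^{-L}h_j+\sum_{k\text{ high}}2^{1-x_k}e^k_j(G).
\end{equation}
The mechanism computes only the \emph{base prices} $q_j=q_j(S)$. The envelopes of $A$, and their coins, exist only in the analysis.

\subsubsection*{The Search}
Every main item keeps a weight for each rung, initially $1$. Round $t\in\{1,\ldots,T\}$ has three steps.
\begin{enumerate}
\item Each main item $j$ chooses the smallest rung $k$ such that rungs $0,\ldots,k$ hold at least half of its total weight. Its price in this round is $2^{x_k}q_j$.
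\item All buffer and main items are auctioned to $A_t$. Every round starts with all of these items available.
\item A main item that was sold at rung $k$ halves its weights on rungs $0,\ldots,k$. A main item that was unsold at rung $k$ halves its weights on rungs $k,\ldots,K$.
\end{enumerate}
The mechanism draws $t^*\in\{1,\ldots,T\}$ uniformly in advance. It simulates rounds $1,\ldots,t^*-1$, runs the auction of round $t^*$ for real, and stops.

\subsection{Proof of Theorem \ref{thm-sub}}\label{subsec-proof}
Once the coins are fixed, Lemma \ref{lem-osp} applies with $G=A_{t^*}$. The mechanism makes $O(nmK)$ value queries and at most $n$ demand queries, and it clearly runs in polynomial time. It remains to bound the welfare.

In the analysis we run all $T$ rounds. Let $\Rev_t$ and $\Util_t$ be the revenue and the total utility in round $t$. The expected welfare of the mechanism is at least
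\begin{equation}\label{eq-welfare}
\frac1T\sum_{t=1}^T\E[\Rev_t+\Util_t].
\end{equation}

We need three lemmas. The first says that envelopes are not too large. The second, which is the heart of the proof, says that little is sold above them. The third is the guarantee of the search.

\begin{lemma}\label{lem-mass}
The $\sigma$-envelope $e$ of $S$ satisfies $\E\big[\sum_{j\text{ non-gift}}e_j\big]\le3L\sigma^2\cdot\OPT$.
\end{lemma}

\begin{lemma}\label{lem-sub}
Let $e$ be the $\sigma$-envelope of $A$, and let $p$ be the prices in round $t$. Let $X$ be the set of main items $j$ that are capped for $A$, are sold in round $t$, and have $p_j\ge2e_j$. Then $\E[p(X)]\le6\cdot\OPT/\sigma$.
\end{lemma}

\begin{lemma}\label{lem-search}
Suppose that a main item is never sold at a rung that is at least $\kappa$, where $0\le\kappa\le K$. Then in at least $T/4$ rounds it is unsold and its rung is at most $\kappa$.
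\end{lemma}

Call an item $j$ \emph{regular} if it is a main item, its owner is in $Z$, it is capped for $S\cup A$, and $q_j(A)\le q_j(S)$. Placing the owner in $Z$ lets us examine what happens to the item in her absence.

\begin{claim}\label{claim-regular}
Every item is regular with probability at least $1/72$.
\end{claim}
\begin{proof}
The first two conditions hold with probability $1/12$. Condition on the item labels, the recipients of the gifts, the buffer levels and the set $Z$. Fix a bidder outside $Z$ with the largest $w_i(j)$. She is in $H$ with probability $1/3$, and then the third condition holds. (If $Z=N$, it holds trivially.) Now condition on $H$ too, which determines whether the third condition holds. Exchanging $S$ and $A$, together with the coins of their envelopes, preserves the distribution and exchanges $q_j(S)$ and $q_j(A)$. So the last condition holds with probability at least $1/2$.
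\end{proof}

If $q_j\le a_j/2$, let $\kappa_j$ be the largest rung whose price is at most $a_j/2$. Every regular item $j$ belongs to at least one of the following sets of regular items:
\begin{itemize}
\item $I_1$: those with $q_j>a_j/2$.
\item $I_2$: those outside $I_1$ that are sold in some round at a low rung $k\ge\kappa_j$.
\item $I_3$: those outside $I_1$ that are sold in some round at a high rung $k\ge\kappa_j$.
\item $I_4$: those outside $I_1$ that are never sold at a rung $k\ge\kappa_j$.
\end{itemize}
Indeed, the price at rung $K$ is at least $2^Lq_j\ge h_j$. A regular item is capped for $A$, so by Lemma \ref{lem-auction} it is never sold at rung $K$. Also, the definition of $\kappa_j$ gives
\begin{equation}\label{eq-next}
a_j\le2\cdot2^{x_{k+1}}q_j\qquad\text{whenever }\kappa_j\le k<K.
\end{equation}
We show that $I_1$ and $I_3$ are negligible, that revenue pays for $I_2$, and that utility pays for $I_4$.

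\begin{claim}\label{claim-negligible}
$\E[a(I_1)+a(I_3)]\le\OPT/144$.
\end{claim}
\begin{proof}
We have $a(I_1)\le2\sum_{j\text{ main}}q_j$. At a high rung, $x_k\ge5d_k$, so $2^{-x_k}\sigma_k^2\le2^{-d_k}$. Lemmas \ref{lem-gift} and \ref{lem-mass}, together with \eqref{eq-q} and \eqref{eq-geom}, give
\[
\E[a(I_1)]\le2\Big(3\mu2^{-L}+\sum_{k\text{ high}}6L2^{-d_k}\Big)\OPT\le\big(6\mu2^{-L}+24L2^{-d}\big)\OPT.
\]

Next, suppose that $j\in I_3$ is sold in round $t$ at a high rung $k\ge\kappa_j$. Since $j$ is regular, its price satisfies
\[
p_j=2^{x_k}q_j(S)\ge2^{x_k}q_j(A)\ge2e^k_j(A).
\]
Thus $j$ belongs to the set $X$ of Lemma \ref{lem-sub} for round $t$ and the envelope $e^k(A)$. By \eqref{eq-next}, $a_j\le2^{d_k+1}p_j$. Summing over rounds and high rungs,
\[
\E[a(I_3)]\le T\sum_{k\text{ high}}2^{d_k+1}\cdot\frac{6\cdot\OPT}{4^{d_k}}\le24T2^{-d}\cdot\OPT.
\]
As $T\le7L$, the two coefficients of $\OPT$ add up to at most
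\[
6\mu2^{-L}+192L2^{-d}\le\frac{6}{2^{11}}+\frac{192}{2^{16}}=\frac3{512}<\frac1{144}.\qedhere
\]
\end{proof}

\begin{claim}\label{claim-paid}
$\E[a(I_2)]\le4\sum_t\E[\Rev_t]$ and $\E[a(I_4)]\le8\sum_t\E[\Util_t]$.
\end{claim}
\begin{proof}
At a low rung $x_{k+1}=x_k+1$. By \eqref{eq-next}, every $j\in I_2$ is therefore sold in some round for at least $a_j/4$. This proves the first inequality.

For the second, let $\mathcal E_{jt}$ be the event that $j$ is a main item, its owner is in $Z$, and in round $t$ it is unsold and has price at most $a_j/2$. By Lemma \ref{lem-search},
\[
\sum_t\Pr[\mathcal E_{jt}]\ge\frac T4\Pr[j\in I_4].
\]
Take an outcome in $\mathcal E_{jt}$ and move the owner of $j$ from $Z$ to $A_t$, keeping all other random choices. The gifts and the sets $H,S,A_1,\ldots,A_{t-1}$ do not change, so neither do the prices in round $t$. The bidders who precede the owner in this round buy the same bundles as before. Hence $j$ is now a bargain in round $t$. The owner joins $A_t$ with $1/T$ times the probability that she joins $Z$, independently of all other choices. So $j$ is a bargain in round $t$ with probability at least $\Pr[\mathcal E_{jt}]/T$. By Lemma \ref{lem-auction},
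\[
\sum_t\E[\Util_t]\ge\sum_j\frac{a_j}{2T}\sum_t\Pr[\mathcal E_{jt}]\ge\frac18\E[a(I_4)].\qedhere
\]
\end{proof}

Combining Claims \ref{claim-regular}, \ref{claim-negligible} and \ref{claim-paid} gives
\[
\frac{\OPT}{72}\le\frac{\OPT}{144}+8\sum_t\E[\Rev_t+\Util_t].
\]
By \eqref{eq-welfare}, the expected welfare is at least $\OPT/(1152\,T)$. Theorem \ref{thm-sub} follows once we prove the three lemmas.

\subsection{Envelopes Are Small: Proof of Lemma \ref{lem-mass}}
Condition on the groups and on the sets $F_i$. This fixes $w$ and $h$. Each non-gift item is now a buffer item with probability $1/2$, independently of the others. The number $e_j$ is determined by the labels, levels and coins of the items before $j$, and $e_j\le h_j$.

Suppose that $e_j>\sigma2^{-L}h_j$. Then exactly one level $\ell\in\{0,\ldots,L-1\}$ satisfies
\[
\sigma2^{-\ell-1}h_j<e_j\le\sigma2^{-\ell}h_j.
\]
Given the earlier items, $j$ is therefore selected with probability $1/(2L\sigma^2)$. It follows that
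\[
\E\Big[\sum_je_j\Big]\le\sigma2^{-L}\,\E\Big[\sum_jh_j\Big]+2L\sigma^2\,\E\Big[\sum_{j\text{ selected}}e_j\Big].
\]
By Lemma \ref{lem-gift} and $2^L\ge3\mu$, the first term is at most $\sigma\cdot\OPT$. By \eqref{eq-Y}, the second is at most $2L\sigma^2\cdot\OPT$. \qed

\subsection{Little Is Sold Above the Envelope: Proof of Lemma \ref{lem-sub}}
Let $U$ be the set of buffer items that are sold in round $t$. Fix a bidder $i\in A_t$. Let $D$ be the bundle she buys, let $X_i=X\cap D$, and let $Y'=Y_i\setminus U$. Nobody buys the items of $Y'$ in this round, so she could have bought $(D\setminus X_i)\cup Y'$. Since she chose $D$,
\[
p(X_i)\le w_i(D)-w_i\big((D\setminus X_i)\cup Y'\big)+\beta(Y')\le w_i(X_i\mid Y')+\beta(Y_i).
\]
The second inequality uses $w_i(D)\le w_i(D\cup Y')$ and submodularity. Moreover,
\begin{align*}
w_i(X_i\mid Y')&\le w_i(X_i\mid Y_i)+w_i(Y_i)-w_i(Y')&&\text{(monotonicity)}\\
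&\le\sum_{j\in X_i}w_i(j\mid Y_i)+e(Y_i\cap U)&&\text{(submodularity and \eqref{eq-Y})}\\
&\le\tfrac12p(X_i)+e(Y_i\cap U)&&\text{(as $w_i(j\mid Y_i)\le e_j\le p_j/2$).}
\end{align*}
Let $Y$ be the set of all selected items. We combine the two bounds and sum over $i\in A_t$. The sets $Y_i$ are disjoint, so
\begin{equation}\label{eq-key}
\tfrac12p(X)\le\beta(Y)+e(Y\cap U).
\end{equation}

Every selected item has $\beta_j<2e_j/\sigma$. By \eqref{eq-Y}, $\beta(Y)\le2\cdot\OPT/\sigma$.

For the last term of \eqref{eq-key}, condition on all random choices of the mechanism. This fixes $U$, and $\beta(U)\le\OPT$ by Lemma \ref{lem-auction}. The mechanism never uses the coins of the envelope of $A$, so each of them is still heads with probability $\sigma^{-2}$. A selected item has a coin that is heads and satisfies $e_j\le\sigma\beta_j$. Thus the conditional expectation of $e(Y\cap U)$ is at most
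\[
\sum_{j\in U}\sigma^{-2}\cdot\sigma\beta_j\le\OPT/\sigma.
\]
Substituting in \eqref{eq-key} gives $\E[p(X)]\le6\cdot\OPT/\sigma$. \qed

\subsection{The Search: Proof of Lemma \ref{lem-search}}
If the item chooses rung $k$, then each of the ranges $0,\ldots,k$ and $k,\ldots,K$ holds at least half of its weight. So every round multiplies the total weight by at most $3/4$. Let $g$ be the number of rounds in which the item is unsold and its rung is at most $\kappa$. By assumption, these are the only rounds in which the weight of rung $\kappa$ is halved. Hence $2^{-g}\le(K+1)(3/4)^T$, and
\[
g\ge T\log\tfrac43-\log(K+1)\ge\big(0.41-\tfrac17\big)T\ge T/4.
\]
This proves the lemma and completes the proof of Theorem \ref{thm-sub}. \qed

\section{A Mechanism for Gross Substitutes Valuations}\label{sec-gs}
For gross substitutes bidders we replace the envelope by a price above which an item is never sold. Consider the auction of a priced set $R$ to a group $G$, and let $R_i$ be the items that remain when bidder $i$ arrives. The \emph{threshold} of a non-gift item $j\notin R$ is
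\[
\tau_j(G,R)=\max_{i\in G}\Big(\max_{Y\subseteq R_i}\big[w_i(Y\cup j)-p(Y)\big]-\max_{Y\subseteq R_i}\big[w_i(Y)-p(Y)\big]\Big).
\]
It is nonnegative and can be computed with $O(n)$ demand and value queries to $G$. Note that $\tau_j(G,\emptyset)=\max_{i\in G}w_i(j)$.

\begin{lemma}\label{lem-threshold}
Suppose that the valuations are gross substitutes.
\begin{enumerate}
\item If $j$ is added to the auction of $R$ to $G$ at a price $x\ge0$, then it is sold when $x<\tau_j(G,R)$ and unsold when $x>\tau_j(G,R)$.
\item If $R\subseteq R'$, the prices agree on $R$, and $j\notin R'$, then $\tau_j(G,R')\le\tau_j(G,R)$.
\end{enumerate}
\end{lemma}
We prove the lemma in Appendix \ref{app-threshold}.

The plan is as follows. For each item, the group with the highest threshold bounds the thresholds of all other groups. A buffer that is priced using this group reduces the sum of the remaining thresholds from $\Delta\cdot\OPT$ to $\log\Delta\cdot\OPT$, up to a factor that depends only on the number of groups. We repeat this step about $\log^*\mu$ times. Different items need different groups, so we prepare a part of the buffer for every possibility.

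\subsection{The Mechanism}
In this section $T=\log^*\mu$ and $B=2T$, and we write $[B]=\{1,\ldots,B\}$. Each bidder independently joins $Z$ with probability $1/2$, and otherwise joins one of $G_1,\ldots,G_B$ uniformly at random.

A \emph{pair} $(P,g)$ consists of a set $P\subseteq[B]$ with $|P|<T$ and an index $g\in[B]\setminus P$. Let $\Pi\le B2^B$ be the number of pairs, and define
\[
L_1=\lceil\log(3\mu)\rceil,\qquad L_{t+1}=\lceil\log(3\Pi^2L_t)\rceil,\qquad J=L_T+5.
\]

\subsubsection*{Buffer Prices}
Each buffer item independently draws a \emph{tag} $(P,g,\ell)$, where $(P,g)$ is a uniform pair and $\ell$ is uniform in $\{1,\ldots,L_{|P|+1}\}$. For $Q\subseteq[B]$, let $R_Q$ be the set of buffer items whose tag satisfies $P\cup\{g\}\subseteq Q$. An item $j$ with tag $(P,g,\ell)$ has the price
\[
2^{-\ell}\,\tau_j(G_g,R_P).
\]
These prices are well defined by induction on $|P|$. To price $R_Q$, we only need to query the groups with indices in $Q$.

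\subsubsection*{Main Prices}
Let $\Gamma\subseteq[B]$ have size at least $T$, and let $j$ be a main item. Start with $P_0=\emptyset$. For $t=1,\ldots,T$, define
\[
c_j^t=\max_{g\in\Gamma\setminus P_{t-1}}\tau_j(G_g,R_{P_{t-1}}),
\]
let $g_t$ be the smallest index that attains the maximum, and let $P_t=P_{t-1}\cup\{g_t\}$. The indices $g_t$ depend on $j$. By Lemma \ref{lem-threshold}, $c_j^1\ge\cdots\ge c_j^T$. Set $c_j(\Gamma)=c_j^T+c_j^1/\mu$.

\subsubsection*{The Sale}
The mechanism runs one of two branches, each with probability $1/2$.
\begin{enumerate}
\item Draw $g^*\in[B]$ uniformly and let $\Gamma=[B]\setminus\{g^*\}$. Price each main item at $2c_j(\Gamma)$. Auction the main items together with $R_\Gamma$ to $G_{g^*}$.
\item Draw $s\in\{0,\ldots,J+1\}$ uniformly. Price each main item at $2^{-s}c_j([B])$. Auction the main items to $Z$.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm-gs}}
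In both branches the prices are computed without querying the buyers, so Lemma \ref{lem-osp} applies. The mechanism computes $O(mB^2)$ thresholds and runs in polynomial time. In the analysis, $c_j^t$, $g_t$ and $P_t$ refer to $\Gamma=[B]$, and $c_j=c_j([B])$. We use the following lemma, which is proved in Subsection \ref{subsec-shrink}.

\begin{lemma}\label{lem-shrink}
For every $t\le T$, $\E\big[\sum_{j\text{ main}}c_j^t\big]\le2^{L_t}\cdot\OPT$. In addition, $L_T=O(T)$.
\end{lemma}

By Lemmas \ref{lem-shrink} and \ref{lem-gift}, $\E[\sum_{j\text{ main}}c_j]\le(2^{L_T}+3)\OPT\le2^{J}\cdot\OPT/16$. So the main items with $c_j>2^Ja_j$ have expected total $a$-value at most $\OPT/16$. Among the main items whose owner is in $Z$, let $I_1$ consist of those with $c_j\le a_j/4$, and let $I_2$ consist of those with $a_j/4<c_j\le2^Ja_j$. An item is main and has its owner in $Z$ with probability $1/6$. Therefore
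\begin{equation}\label{eq-gs}
\E[a(I_1)+a(I_2)]\ge\big(\tfrac16-\tfrac1{16}\big)\OPT\ge\OPT/10.
\end{equation}
Both $B$ and $J$ are $O(\log^*\mu)$, so the theorem follows from \eqref{eq-gs} and the next two claims.

\begin{claim}
The expected welfare of the first branch is at least $\E[a(I_1)]/(4B)$.
\end{claim}
\begin{proof}
Fix labels, gifts, tags and groups for which $j\in I_1$. Let $g$ be one of the $B/2$ indices outside the set $P_T$ of item $j$, and suppose that $g^*=g$. The index $g$ is never chosen in the definition of $c_j$, so $c_j([B]\setminus\{g\})=c_j$. Thus $j$ is priced at $2c_j\le a_j/2$.

We claim that $G_g$ does not buy $j$. The other items on sale include $R_{P_{T-1}}$, and $\tau_j(G_g,R_{P_{T-1}})\le c_j^T\le c_j$. If $c_j>0$, then $j$ is unsold by Lemma \ref{lem-threshold}. If $c_j=0$, then $c_j^1=0$, so $w_i(j)=0$ for all $i\in G_g$, and $j$ is unsold by Lemma \ref{lem-auction}.

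Now move the owner of $j$ from $Z$ to $G_g$. When $g^*=g$, this changes neither the prices nor the purchases of the bidders before her, so $j$ becomes a bargain. She joins $G_g$ with $1/B$ times the probability that she joins $Z$, and $g^*=g$ has probability $1/B$. Summing over the $B/2$ choices of $g$, item $j$ is a bargain with probability at least $\Pr[j\in I_1]/(2B)$. Lemma \ref{lem-auction} completes the proof.
\end{proof}

\begin{claim}
The expected welfare of the second branch is at least $\E[a(I_2)]/(4(J+2))$.
\end{claim}
\begin{proof}
For each $j\in I_2$, one of the $J+2$ values of $s$ puts its price in $(a_j/4,a_j/2]$. In that case, either $j$ is sold and brings revenue at least $a_j/4$, or it is unsold and hence a bargain. The claim follows from Lemma \ref{lem-auction}.
\end{proof}

\subsection{Thresholds Shrink Quickly: Proof of Lemma \ref{lem-shrink}}\label{subsec-shrink}
We use induction on $t$. The case $t=1$ follows from Lemma \ref{lem-gift}. For the inductive step, let $t<T$. For every pair $(P,g)$ consider the auction of $R_P$ to $G_g$, and let $r_j$ be the total revenue from item $j$ in these $\Pi$ auctions. By Lemma \ref{lem-auction}, $\sum_jr_j\le\Pi\cdot\OPT$.

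Fix an item $j$, the groups, and the random choices of all other items. Let $c_j^t$, $c_j^{t+1}$ and the indices $g_1,\ldots,g_{t+1}$ be those obtained when $j$ is a main item. Suppose that $c_j^{t+1}>2^{-L_t}c_j^t$. Since $c_j^{t+1}\le c_j^t$, some $\ell\in\{1,\ldots,L_t\}$ satisfies
\[
c_j^{t+1}/2\le2^{-\ell}c_j^t<c_j^{t+1}.
\]
Make $j$ a buffer item with tag $(P_{t-1},g_t,\ell)$ instead. This has $1/(\Pi L_t)$ times the probability that $j$ is main. The sets $R_Q$ with $Q\subsetneq P_t$ do not contain $j$, so they and their prices do not change. Hence $R_{P_t}$ gains the item $j$ at the price $2^{-\ell}c_j^t$, and its other items keep their prices. By Lemma \ref{lem-threshold}, $j$ is sold in the auction of the pair $(P_t,g_{t+1})$, so $r_j\ge c_j^{t+1}/2$.

Whether or not $c_j^{t+1}>2^{-L_t}c_j^t$, averaging and summing over the items now gives
\[
\E\Big[\sum_{j\text{ main}}c_j^{t+1}\Big]\le2^{-L_t}\,\E\Big[\sum_{j\text{ main}}c_j^t\Big]+2\Pi L_t\,\E\Big[\sum_jr_j\Big]\le(1+2\Pi^2L_t)\OPT\le2^{L_{t+1}}\OPT.
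\]

It remains to bound $L_T$. Let $\gamma=1+\log(3\Pi^2)$. Then $3\le\gamma=O(T)$ and $L_{t+1}\le\gamma+\log L_t$. Let $y_1=\log\mu$ and $y_{t+1}=\log y_t$, so that $y_t>1$ for $t<T$ and $y_T\le1$. We show that $L_t\le2\gamma+y_t$ for all $t\le T$. This holds for $t=1$. If it holds for some $t<T$, then $L_t\le(2\gamma+1)y_t\le2^\gamma y_t$, and so $L_{t+1}\le2\gamma+y_{t+1}$. Thus $L_T\le2\gamma+1=O(T)$. \qed

\appendix
\section{Missing Proofs}\label{app}
\subsection{Proofs of the Basic Observations (Lemmas \ref{lem-gift}, \ref{lem-auction} and \ref{lem-osp})}\label{app-basic}
\begin{proof}[Proof of Lemma \ref{lem-gift}]
Each term is at most $\OPT$, so the sum is at most $m\cdot\OPT$. The sum is also at most $\sum_i\sum_jv_i(j\mid F_i\setminus j)$. The event $j\in F_i$ has probability $1/(3n)$ and is independent of $F_i\setminus j$. By submodularity,
\[
\frac1{3n}\sum_{i}\sum_j\E[v_i(j\mid F_i\setminus j)]=\E\Big[\sum_i\sum_{j\in F_i}v_i(j\mid F_i\setminus j)\Big]\le\E\Big[\sum_iv_i(F_i)\Big]\le\OPT.
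\]
So the expectation in the lemma is at most $\min\{m,3n\}\cdot\OPT$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-auction}]
A bidder who buys $X$ could have bought nothing, so $p(X)\le w_i(X)\le v_i(X)$. The purchased bundles are disjoint, which gives part 1. If $p_j\ge w_i(j)$, removing $j$ from a bundle does not lower her utility, and the tie-breaking rule prefers the smaller bundle. This gives part 2. For part 3, let $X$ be the set of bargains that bidder $i$ owns. She can buy $X$, so by \eqref{eq-support} her utility is at least $v_i(X\cup F_i)-p(X)\ge a(X)/2$. Now sum over $i\in G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-osp}]
A bidder outside $G$ has the same bundle and the same payment at all leaves, so answering truthfully is obviously dominant for her. A bidder in $G$ speaks once, to name a bundle of remaining items. This message determines her bundle and her payment, and the prescribed message maximizes her utility. So it is obviously dominant too. Prices are nonnegative and buying nothing is always allowed, which gives the other two properties. (Our mechanisms replace a negative price by $0$. This can only be needed after untruthful answers.)
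\end{proof}

\subsection{Proof of Lemma \ref{lem-threshold}}\label{app-threshold}
Until somebody buys $j$, the auction with $j$ proceeds exactly like the auction without it, because the tie-breaking rule is a fixed order on bundles. If $x>\tau_j(G,R)$, every bidder strictly prefers her best bundle without $j$ to every bundle with $j$. If $x<\tau_j(G,R)$, the bidder who attains the threshold buys $j$, unless it was sold before she arrives. This proves part 1.

For part 2, fix the prices, and let $C_i(W)$ be the bundle that bidder $i$ buys when the available set is $W$. We first show that
\begin{equation}\label{eq-subst}
C_i(W')\cap W\subseteq C_i(W)\qquad\text{whenever }W\subseteq W'.
\end{equation}
Give the items of $F_i$ the price $0$, give each $y\in W'$ the price $p_y+\varepsilon2^y$, and give all other items a price above $v_i(M)$. For small $\varepsilon>0$, every bundle that $v_i$ demands consists of $C_i(W')$ and a subset of $F_i$. Now raise the prices of $W'\setminus W$ above $v_i(M)$. If $\varepsilon$ is small enough, every demanded bundle now consists of $C_i(W)$ and a subset of $F_i$. The gross substitutes condition gives \eqref{eq-subst}.

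Suppose that $\tau_j(G,R)<x<\tau_j(G,R')$, and add $j$ to both auctions at the price $x$. By \eqref{eq-subst}, $W\subseteq W'$ implies $W\setminus C_i(W)\subseteq W'\setminus C_i(W')$. By induction on the bidders, every item that remains at the end of the smaller auction also remains at the end of the larger one. But by part 1, $j$ is unsold in the smaller auction and sold in the larger one, a contradiction. \qed

\end{document}
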